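\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ipr}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Analytic cycles on $q$-complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for $q$-complete manifolds in every codimension $p\geq q$, in a sharp integral form: a class in $H^{2p}(X,\Z)$ is carried by an analytic cycle if and only if it comes from complex cobordism. In particular, a fixed multiple of every class is analytic. The range $p\geq q$ is optimal. The proof is an Oka principle for proper holomorphic maps. It lifts the boundary of a Stein domain across critical points of arbitrary index by means of weights that vary from one boundary point to another.
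\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $\dbar$-problem and analytic cycles}
In this paper, we determine the cohomology classes of even degree at least $2q$ on a $q$-complete manifold that are carried by analytic subvarieties. The only hypothesis is a count of the positive eigenvalues of a complex Hessian, and the answer is purely topological.

A smooth function on an $n$-dimensional complex manifold $X$ is \emph{$q$-convex} if its complex Hessian has at least $n-q+1$ positive eigenvalues at each point. The manifold is \emph{$q$-complete} if it has a $q$-convex exhaustion function, so the $1$-complete manifolds are the Stein manifolds. Andreotti and Grauert \cite{AG} showed that the $\dbar$-equation on a $q$-complete manifold is solvable for $(p,j)$-forms with $j\geq q$. Chakrabarti, Harrington and Raich \cite{CHR} gave metric-independent conditions for the corresponding $L^2$ statement on $Z(q)$-domains.

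Solvability of $\dbar$ has a geometric counterpart. For $p\geq q$, the vanishing theorem implies that every class in $H^{2p}(X,\C)$ contains a closed $(p,p)$-form, so Hodge theory gives no obstruction to representing a class by a subvariety. The \emph{Hodge conjecture for $q$-complete manifolds} asks whether every integral class has a multiple that is so represented.

Two cases were known. For Stein manifolds the answer is affirmative by Grauert's Oka principle for vector bundles (see Cornalba and Griffiths \cite{CG}). Here multiples are needed in general, as Buh\v{s}taber \cite{Bu} showed by using the obstructions of Atiyah and Hirzebruch \cite{AH}. For $1<q<n$, Forstneri\v{c}, Smrekar and Sukhov \cite{FSS} settled the top degree $2p=n+q-1$ for manifolds of finite topology, and for the inverse limit of the cohomology groups of an exhaustion in general.

The restriction to the top degree reflects a real difficulty. Drinovec Drnov\v{s}ek and Forstneri\v{c} \cite{DF10}, building on work of Dor \cite{Dor}, showed how to push the boundary of a subvariety of codimension $p\geq q$ to higher levels of the exhaustion, provided that there are no critical points of index greater than $2p$. At a critical point of higher index the boundary may link the stable disc, and the Atiyah--Hirzebruch obstructions show that the push is sometimes impossible. Our task is to carry it out whenever topology permits.

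\subsection{Results}
An \emph{analytic cycle} of codimension $p$ is a locally finite sum $\sum n_iZ_i$, where $n_i\in\Z$ and each $Z_i$ is a closed irreducible analytic set of codimension $p$. It is \emph{effective} if all $n_i>0$. We write $MU^*$ for complex cobordism.

\begin{thm}\label{thm-hodge}
Let $X$ be a $q$-complete manifold of dimension $n$, let $q\leq p\leq n-1$, and let $\alpha\in H^{2p}(X,\Z)$. The following are equivalent:
\begin{enumerate}
\item $\alpha$ is the class of an analytic cycle;
\item $\alpha$ is the class of an effective analytic cycle whose support is a Stein space;
\item $\alpha$ lies in the image of the natural map $MU^{2p}(X)\to H^{2p}(X,\Z)$.
\end{enumerate}
There is an integer $m\geq1$, depending only on $n$, such that $m\alpha$ always has these properties. If $2p\geq n+q-3$, then $\alpha$ itself always has them.
\end{thm}

No finiteness is assumed of the topology of $X$. The implication (1)$\Rightarrow$(3) is well known (see Totaro \cite{To}). I am not aware of an earlier proof of its converse even for Stein manifolds. The bound $p\geq q$ cannot be lowered: for $1\leq p<q$ there are $q$-complete manifolds with classes of which no nonzero multiple is analytic. On these examples, deciding which classes are analytic is the classical Hodge problem (see Section~\ref{sec-examples}), which we do not address.

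Theorem~\ref{thm-hodge} is a consequence of the following Oka principle.

\begin{thm}\label{thm-oka}
Let $X$ be a $q$-complete manifold of dimension $n$ and let $1\leq k\leq n-q$. Let $\Sigma$ be a stably complex manifold of real dimension $2k$ without boundary, and let $g:\Sigma\to X$ be a proper continuous map. Then there are an open set $Y\subset\Sigma$, a Stein structure on $Y$ which induces the given stable complex structure up to homotopy, and a proper continuous map
\[
H:\bigl(\Sigma\times[0,1)\bigr)\cup\bigl(Y\times\{1\}\bigr)\to X
\]
such that $H(\cdot,0)=g$ and $f=H(\cdot,1):Y\to X$ is holomorphic.

In particular, for $q\leq p\leq n-1$, every class in $MU^{2p}(X)$ is represented by a finite holomorphic map from a Stein manifold.
\end{thm}

We give two applications. The first concerns the domains of \cite{CHR}.

\begin{cor}\label{cor-zq}
Let $\Omega$ be a smoothly bounded relatively compact domain in an $n$-dimensional complex manifold, and let $\vp$ be $q$-convex near $\overline\Omega$, where $1\leq q\leq n-1$. Suppose that at each boundary point the Levi form and the complex Hessian of $\vp$ are both positive on some $(n-q)$-dimensional subspace of $T^{1,0}(\partial\Omega)$. Then $H^{2p}(\Omega,\Q)$ is spanned by classes of analytic cycles for every $p\geq q$.
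\end{cor}

The second concerns projective manifolds. By \cite{CG}, a rational class of even degree becomes analytic when an ample divisor is removed. We show that it suffices to remove a subvariety of the same dimension as the cycle.

\begin{cor}\label{cor-proj}
Let $Z$ be a connected projective manifold of dimension $n$, let $1\leq p\leq n-1$, and let $T\neq Z$ be the common zero set of $p$ sections of an ample line bundle. Then every class in $H^{2p}(Z,\Q)$, of type $(p,p)$ or not, restricts on $Z\setminus T$ to a rational multiple of the class of an effective analytic cycle.
\end{cor}

The proof of Theorem~\ref{thm-oka} makes $g$ holomorphic on larger and larger Stein domains $S\subset\Sigma$, while raising the image of $\Sigma\setminus S$ to higher levels of the exhaustion. In Section~\ref{sec-lift} we show that the boundary of $S$ can be lifted by a \emph{family} of weights $\psi_s$, depending continuously on $s\in\Sigma$. For a single weight this is the lifting method of \cite{Dor,DF10}. In Section~\ref{sec-critical} we treat a critical point. The part of $\Sigma\setminus S$ that maps to the stable disc has dimension less than $k$, so it can be absorbed into $S$ by the handle attachments of Eliashberg \cite{El} and Forstneri\v{c} and Slapar \cite{FS}. Each remaining point $s$ then has a preferred direction of escape from the stable disc. We tilt the weight in that direction, so that for $\psi_s$ the point $g(s)$ is already above the critical level. This choice of weights is the main new idea.

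\section{Definitions and preliminaries}

Manifolds are second countable. We may assume that $X$ is connected, and we fix a complete Riemannian metric on it. We also fix $1\leq k\leq n-q$ and a $q$-convex exhaustion $\vp$. After a small perturbation, $\vp$ is a Morse function with distinct critical values.

\subsection{Complex Hessians}
The complex Hessian of a $q$-convex function is positive on a subspace of dimension $k+1$. We use this in two ways.

\begin{lem}\label{lem-index}
At a critical point of a $q$-convex function, the real Hessian has at least $n-q+1\geq k+1$ positive eigenvalues.
\end{lem}

\begin{proof}
Let the complex Hessian be positive on a complex subspace $V$ of dimension $n-q+1$, and let $Q$ be the real Hessian. Then $Q(v)+Q(iv)>0$ for $0\neq v\in V$. So a real subspace $N\subset V$ on which $Q\leq0$ satisfies $N\cap iN=0$, and has at most half the real dimension of $V$.
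\end{proof}

In particular, $X$ has the homotopy type of a CW complex of dimension at most $n+q-1$.

\begin{lem}\label{lem-convex}
If $\psi$ is $q$-convex and $d\psi(x_0)\neq0$, there are holomorphic coordinates $(z,w)\in\C^{k+1}\times\C^{n-k-1}$ centered at $x_0$ such that, at $x_0$, the real Hessian of $\psi$ in $z$ is positive definite and $\partial\psi/\partial z_{k+1}\neq0$.
\end{lem}

\begin{proof}
The $(k+1)$-planes on which the complex Hessian is positive form a nonempty open set, so one of them is not contained in $\ker\partial\psi$. In suitable coordinates,
\[
\psi(z,0)=\psi(0)+2\re\bigl(z_{k+1}+P(z)\bigr)+L(z)+O(|z|^3),
\]
where $P$ is a holomorphic quadratic form and $L$ is a positive Hermitian form. Replace $z_{k+1}$ by $z_{k+1}+P(z)$.
\end{proof}

\subsection{Stein domains}\label{sec-stein}
A \emph{Stein domain} is a compact set $S=\{\rho\leq0\}$ in a complex manifold, where $\rho$ is smooth and strictly plurisubharmonic near $S$ and $d\rho\neq0$ on the boundary $bS$. It may be disconnected or empty. A map is \emph{holomorphic on $S$} if it is holomorphic in a neighborhood of $S$. We use the following known facts.

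\begin{enumerate}
\item[(F1)] If $S$ is connected, there is a holomorphic embedding of $S$ in the closure of a smoothly bounded strongly convex domain $B\subset\C^M$ which takes $bS$ into $bB$ \cite{Fo}.
\item[(F2)] For a holomorphic vector bundle $E$ on $S$, there is a linear operator, bounded in the sup norm, that solves $\dbar u=\omega$ for bounded continuous $\dbar$-closed $E$-valued $(0,1)$-forms $\omega$ on $\inte S$, with $u$ continuous on $S$ \cite{HL}.
\item[(F3)] If $f:S\to X$ is holomorphic, there is a holomorphic map $(s,\beta)\mapsto\Theta_s(\beta)$ from a neighborhood of the zero section of $f^*TX$ to $X$, with $\Theta_s(0)=f(s)$ and with each $\Theta_s$ biholomorphic near $0$. This follows from Siu's theorem on Stein neighborhoods, applied to the graph of $f$ \cite{Siu,Fbook}.
\item[(F4)] A continuous map $S\to X$ that is holomorphic in $\inte S$ is a uniform limit of maps holomorphic on $S$ \cite{DF08}.
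\item[(F5)] Let $S$ lie in a $2k$-dimensional manifold, and let $D$ be an embedded disc of dimension less than $k$, attached transversally to $S$ from the outside along its boundary. Let $J$ be an almost complex structure near $S\cup D$ extending that of $S$, and let $K\subset\inte S$ be compact and holomorphically convex. After an arbitrarily small perturbation of $bS$, an arbitrarily $C^0$-small isotopy of $D$ through such discs, and a homotopy of $J$ supported near $D$ and fixed near $S$, the following hold. The structure $J$ is integrable near $S\cup D$. The set $S\cup D$ has a basis of regular neighborhoods that are Stein domains in which $K$ is holomorphically convex. A continuous map to $X$ that is holomorphic on $S$ is a uniform limit, on $S\cup D$, of maps holomorphic near $S\cup D$. See \cite{El,CE} for the handles, and \cite{FS} for the handles together with the approximation theorem.
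\end{enumerate}

\begin{defn}
A \emph{pair} $(S,g)$ consists of a proper continuous map $g:\Sigma\to X$ and a compact domain $S\subset\Sigma$ with the structure of a Stein domain, such that this structure induces the stable complex structure of $\Sigma$ near $S$ and $g$ is holomorphic on $S$. The pair is \emph{above level $c$} if $\vp\circ g>c$ on $\Sigma\setminus\inte S$. A \emph{deformation} of $g$ is a homotopy $g_t$, $0\leq t\leq1$, with $g_0=g$, that is stationary outside a compact set.
\end{defn}

We shall replace the stable complex structure of $\Sigma$ by homotopic ones without changing the notation. We also use repeatedly that a map on a closed set which is uniformly close to $g$ can be reached from $g$ by a uniformly small deformation, obtained by moving along short geodesics and cutting off.

\section{Some results from approximation theory}

\subsection{Sums of peak functions}
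The next lemma produces $k$ holomorphic functions with no common zero on $bS$, which can be multiplied by arbitrary continuous coefficients and remain nearly holomorphic. Sums of peak functions are a standard tool for constructing proper maps \cite{Lo,Dor,DF10}. The lower bound, which is uniform in the scale, is in the spirit of Donaldson's quantitative transversality \cite{Don}. We obtain it from the Lov\'asz local lemma \cite{AS}, in the following form. Suppose each of finitely many events has probability at most $\pi$ and is mutually independent of all but at most $d$ of the others. If $e\pi(d+1)\leq1$, then with positive probability none of the events occurs.

\begin{lem}\label{lem-peak}
Let $S$ be a Stein domain of dimension $k$. There is a constant $\eta=\eta(S)>0$ with the following property. Given a continuous map $A:S\to\Hom(\C^k,\C^n)$, a compact set $K\subset\inte S$ and $\ep>0$, there are holomorphic maps $\zeta:S\to\C^k$ and $G:S\to\C^n$ such that $|G-A\zeta|\leq\ep$ on $S$ and
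\begin{equation}\label{eq-zeta}
|\zeta|\leq1\ \text{ on }S,\qquad |\zeta|\geq\eta\ \text{ on }bS,\qquad|\zeta|\leq\ep\ \text{ on }K.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $S$ is connected and embedded as in (F1). Below, $c$ and $C$ denote positive constants depending only on this embedding. Let $\nu$ be the outer unit normal of $B$. For small $\delta>0$, choose a maximal $\delta$-separated set $\{p_i\}\subset bS$ and put
\[
h_i(s)=\exp\bigl(-\delta^{-2}\ipr{p_i-s,\nu(p_i)}\bigr).
\]
By strong convexity,
\[
|h_i(s)|\leq e^{-c|s-p_i|^2/\delta^2}\ \text{ on }S,\qquad |h_i(s)|\geq e^{-C|s-p_i|^2/\delta^2}\ \text{ on }bS.
\]
A ball of radius $R\delta$ in $\C^M$ contains at most $(2R+1)^{2M}$ of the points $p_i$. Hence
\begin{equation}\label{eq-tail}
\sum_{|s-p_i|\geq R\delta}|h_i(s)|\leq C_0e^{-cR^2/2},\qquad s\in S,\ R\geq0,
\end{equation}
with $C_0$ independent of $\delta$.

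Choose vectors $c_i$ independently and uniformly from the unit ball of $\C^k$. Let $\tau>0$ be small and put $R=\log(1/\tau)$. Let $B_j\subset bS$ be the closed geodesic ball of radius $2\delta$ about $p_j$. For small $\delta$ these balls are geodesically convex and cover $bS$, and $|h_j|\geq1/C$ on $B_j$. Set
\[
u_j=\sum_{0<|p_i-p_j|\leq R\delta}c_i\,\frac{h_i}{h_j}.
\]
The gradient of $h_i/h_j$ has norm at most $C\delta^{-2}|\nu(p_i)-\nu(p_j)|\,|h_i/h_j|$. Since $\nu$ is Lipschitz, \eqref{eq-tail} gives on $B_j$
\[
|du_j|\leq C\delta^{-2}\sum_i|p_i-p_j|\,|h_i|\leq C/\delta .
\]
As $bS$ has real dimension $2k-1$, the set $u_j(B_j)\subset\C^k$ is covered by $C\tau^{1-2k}$ balls of radius $\tau$. Its $\tau$-neighborhood therefore has volume at most $C\tau$. Since $u_j$ does not involve $c_j$, the event
\[
E_j=\Bigl\{\min_{B_j}|c_j+u_j|\leq\tau\Bigr\}
\]
has probability at most $C\tau$. This event is mutually independent of the events $E_l$ with $|p_l-p_j|>2R\delta$, and there are at most $(4R+1)^{2M}$ other indices $l$.

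Now $\tau(4R+1)^{2M}\to0$ as $\tau\to0$. So, for small $\tau$ independent of $\delta$, the local lemma provides coefficients $c_i$ for which no $E_j$ occurs. Then on $B_j$
\[
\Bigl|\sum_ic_ih_i\Bigr|\geq\frac{\tau}{C}-C_0e^{-c(R-2)^2/2}\geq\frac{\tau}{2C},
\]
provided that $\tau$ is small enough. Fix such a $\tau$ and put
\[
\eta=\frac{\tau}{2CC_0},\qquad\zeta=\frac1{C_0}\sum_ic_ih_i,\qquad G=\frac1{C_0}\sum_iA(p_i)c_ih_i.
\]
The first two bounds in \eqref{eq-zeta} hold. As $\delta\to0$, \eqref{eq-tail} shows that $\zeta\to0$ uniformly on $K$. Together with the uniform continuity of $A$, it also shows that
\[
|G-A\zeta|(s)\leq C_0^{-1}\sum_i|A(p_i)-A(s)|\,|h_i(s)|\to0
\]
uniformly on $S$.
\end{proof}

\subsection{Adding a correction in a chart}
The following is an instance of the gluing method in \cite{Fbook}. We identify a chart $U\subset X$ with an open subset of $\C^n$.

\begin{lem}\label{lem-glue}
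Let $f:S\to X$ be holomorphic. Let $A:S\to\Hom(\C^k,\C^n)$ be continuous with $\supp A\subset f^{-1}(U)$, and suppose that $f(s)+A(s)\xi\in U$ whenever $s\in\supp A$ and $|\xi|\leq1$. Given a compact set $K\subset\inte S$ and $\ep>0$, there are a map $\zeta$ satisfying \eqref{eq-zeta} and a holomorphic map $f':S\to X$ with
\[
\dist(f',f+A\zeta)<\ep\quad\text{on }S.
\]
Here $f+A\zeta$ means $f$ outside $\supp A$.
\end{lem}

\begin{proof}
Let $O_0=S\setminus\supp A$. Let $O_1$ be a relatively open neighborhood of $\supp A$, so small that the points $f(s)+A(s)\xi$, for $s\in O_1$ and $|\xi|\leq1$, stay in a compact subset of $U$. We work in the Banach spaces of bounded continuous sections of $f^*TX$ over $O_0$, $O_1$ and $O_0\cap O_1$ that are holomorphic at interior points of $S$.

Choose a smooth function $\chi$ supported in $O_1$ and equal to $1$ near $\supp A$. For a section $\sigma$ over $O_0\cap O_1$, solve $\dbar u=\sigma\,\dbar\chi$ on $S$ by (F2). The formulas $T_0\sigma=\chi\sigma-u$ and $T_1\sigma=(\chi-1)\sigma-u$ define bounded linear maps to the sections over $O_0$ and $O_1$, and $T_0\sigma-T_1\sigma=\sigma$.

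Take $\zeta$ and $G$ from Lemma~\ref{lem-peak}, with a small $\ep'$ in place of $\ep$. Then $|G|\leq\ep'$ on $O_0$. With $\Theta$ as in (F3), put
\[
\gamma(s,\beta)=\Theta_s^{-1}\bigl(\Theta_s(\beta)+G(s)\bigr)-\beta,\qquad s\in O_0\cap O_1.
\]
This is defined and of size $O(\ep')$ for $\beta$ in a fixed ball. By the Cauchy estimates, its Lipschitz constant in $\beta$ is $O(\ep')$ on a smaller ball. The contraction principle gives a section $\sigma=O(\ep')$ with $\sigma=\gamma(\cdot,T_1\sigma)$. This equation says that
\[
\Theta_s(T_0\sigma(s))=\Theta_s(T_1\sigma(s))+G(s),\qquad s\in O_0\cap O_1.
\]
Use the left side on $O_0$ and the right side on $O_1$. We obtain a continuous map $S\to X$, holomorphic in $\inte S$, within $O(\ep')$ of $f+A\zeta$. Now apply (F4).
\end{proof}

\section{Lifting the boundary with a family of weights}\label{sec-lift}

By a \emph{family of weights} we mean a function $\psi(s,x)=\psi_s(x)$ on $\Sigma\times X$ with the following properties: each $\psi_s$ is $q$-convex, $\psi$ and its derivatives in $x$ are continuous on $\Sigma\times X$, and $\psi_s(x)-\vp(x)$ is bounded on $\Sigma\times X$. No regularity in $s$ beyond continuity is required.

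\begin{prop}\label{prop-lift}
Let $\psi$ be a family of weights such that no $\psi_s$ has a critical value in $[a,b]$. Let $(S,g)$ be a pair with $\psi_s(g(s))>a$ on $\Sigma\setminus\inte S$. Given a compact set $K\subset\inte S$ and $\ep>0$, there is a deformation $g_t$ such that $g_1$ is holomorphic on $S$ and
\begin{enumerate}
\item $\psi_s(g_1(s))>b$ for $s\in\Sigma\setminus\inte S$;
\item $\psi_s(g_t(s))>\psi_s(g(s))-\ep$ for all $s$ and $t$;
\item $\dist(g_t,g)<\ep$ on $K$ for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $g$ is proper, $\psi_s(g(s))-a$ has a positive lower bound on $\Sigma\setminus\inte S$. We take $\ep$ smaller than this bound. We first achieve (1) on $bS$. Choose $b'>b$ such that $d\psi_s(x)\neq0$ on the compact set
\[
\mathcal K=\{(s,x)\in bS\times X:\ a\leq\psi_s(x)\leq b'\}.
\]

By Lemma~\ref{lem-convex} and continuity, $\mathcal K$ is covered by finitely many relatively compact open sets $V_j\times U_j\subset\Sigma\times X$, $1\leq j\leq J$, of the following kind. The set $U_j$ is a convex chart with coordinates $(z,w)$ that extend past its closure. On $V_j\times U_j$, the real Hessian of $\psi_s$ in $z$ is at least $2\kappa>0$ and $\partial\psi_s/\partial z_{k+1}\neq0$. The last condition gives a continuous family of linear isometries $\Lambda_j(s,x)$ from $\C^k$ onto $\{(z,0):\partial_z\psi_s(x)\cdot z=0\}$. By Taylor's formula,
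\begin{equation}\label{eq-gain}
\psi_s\bigl(x+\Lambda_j(s,x)\xi\bigr)\geq\psi_s(x)+\kappa|\xi|^2
\end{equation}
whenever $s\in V_j$ and both points lie in $U_j$. Choose continuous functions $0\leq\chi_j\leq1$ with compact support in $V_j\times U_j$ and with $\max_j\chi_j=1$ on $\mathcal K$. Let $r>0$ be small.

We describe one \emph{round} of modifications. Put $g^0=g$. For $j=1,\dots,J$ in turn, set
\[
A_j(s)=r\,\chi_j(s,g^0(s))\,\Lambda_j(s,g^{j-1}(s)),\qquad s\in\Sigma,
\]
extended by zero where $\chi_j(s,g^0(s))=0$. Apply Lemma~\ref{lem-glue} to $g^{j-1}|_S$ and $A_j|_S$, and extend the resulting map $\zeta$ continuously to $\Sigma$ with $|\zeta|\leq1$. Deform $g^{j-1}$ by $g^{j-1}+tA_j\zeta$, $0\leq t\leq1$. Then make an arbitrarily small further deformation to a map $g^j$ that equals $f'$ near $S$.

Each step moves points by $O(r)$, so $\dist(g^{j-1},g^0)=O(Jr)$. Thus, if $r$ is small, then for $(s,g^0(s))\in\supp\chi_j$ the closed coordinate ball of radius $r$ about $g^{j-1}(s)$ lies in $U_j$. This shows that the construction is legitimate. The choice of $r$ depends on the cover and the functions $\chi_j$, but not on $g^0$.

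Write $o(1)$ for errors that we can make as small as we wish. By \eqref{eq-gain}, $\psi_s(g(s))$ never decreases by more than $o(1)$ during the round. By \eqref{eq-zeta}, the map moves by $o(1)$ on $K$. If $s\in bS$ and $(s,g^0(s))\in\mathcal K$, then $\chi_j(s,g^0(s))=1$ for some $j$, and the $j$th step increases $\psi_s(g(s))$ by at least $\kappa r^2\eta^2-o(1)$. Therefore
\[
\min_{bS}\psi_s(g^J(s))\geq\min\Bigl\{\min_{bS}\psi_s(g^0(s))+\kappa r^2\eta^2,\ b'\Bigr\}-o(1).
\]
The domain $S$ has not changed, so the gain $\kappa r^2\eta^2$ is the same in every round. After a number of rounds that is fixed in advance, we reach a map $\tilde g$ with $\psi_s(\tilde g(s))>b$ on $bS$. Properties (2) and (3) hold if the errors are small enough.

The set $Z=\{s\notin\inte S:\psi_s(\tilde g(s))\leq b\}$ is compact and disjoint from $S$, and $\psi_s(\tilde g(s))>a$ on it. Choose a continuous function $0\leq\omega\leq1$, equal to $1$ on $Z$, with compact support in $\Sigma\setminus S$. Move $\tilde g(s)$ along the flow of $\nabla\psi_s/(1+|\nabla\psi_s|)$ for time $T\omega(s)$. This does not decrease $\psi_s$ and does not change the map near $S$. Since $|\nabla\psi_s|$ has a positive lower bound for $s\in Z$ and $a\leq\psi_s\leq b$, we obtain (1) when $T$ is large.
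\end{proof}

\section{Constructing weights at a critical point}\label{sec-critical}

\subsection{Attaching handles}
The next lemma is the construction of \cite{FS}, with a record of where the handles are mapped.

\begin{lem}\label{lem-handle}
Let $(S,g)$ be a pair and let $K\subset\inte S$ be compact and holomorphically convex. Let $O\Subset\Sigma\setminus K$ and $U\subset X$ be open sets with $g(\overline O)\subset U$. Let $N\subset\Sigma$ be obtained from $S$ by attaching, inside $O$, finitely many handles of index less than $k$. Given $\ep>0$, there are a homotopy of the stable complex structure that is fixed near $K$, a Stein structure on $N$, and a deformation $g_t$, such that
\begin{enumerate}
\item $(N,g_1)$ is a pair, the complex structure is unchanged near $K$, and $K$ is holomorphically convex in $\inte N$;
\item $g_t(\overline O)\subset U$, and $\dist(g_t,g)<\ep$ outside $O$, for all $t$.
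\end{enumerate}
\end{lem}

\begin{proof}
By induction we may assume that there is one handle, with core $D\subset O$. The map $SO(2k)/U(k)\to SO/U$ is $(2k-1)$-connected. So, after a homotopy that is fixed near $S$, the stable structure near $S\cup D$ is induced by an almost complex structure extending that of $S$.

Apply (F5), keeping $D$ inside $O$. We obtain a Stein domain $S'$, which is a thin regular neighborhood of $S\cup D$, and a map holomorphic on $S'$ that is uniformly close to $g$ there. An arbitrarily small deformation of $g$ then gives a map $\tilde g$ that is holomorphic on $S'$.

By isotopy extension and the uniqueness of tubular neighborhoods, there is an isotopy $h_t$ of $\Sigma$, starting at the identity, with $h_1(N)=S'$. It is the composition of an isotopy supported in $O$ and an arbitrarily small isotopy supported in a collar of $bS$. In particular, it is fixed near $K$. Continue the deformation by $\tilde g\circ h_t$, and pull back the structures by $h_t$. Then (1) holds. So does (2), because $g(\overline O)$ is a compact subset of $U$.
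\end{proof}

\subsection{Crossing a critical level}

\begin{prop}\label{prop-cross}
Let $c<c'$ be regular values of $\vp$ such that $\{c\leq\vp\leq c'\}$ contains at most one critical point. Let $(S,g)$ be a pair above level $c$. Let $K\subset\inte S$ be a compact holomorphically convex set with $\vp\circ g>c$ on $\Sigma\setminus K$, and let $\ep>0$. After a homotopy of the stable complex structure that is fixed near $K$, there are a deformation $g_t$ and a pair $(N,g_1)$ above level $c'$, with $S\subset N$, such that
\begin{enumerate}
\item the complex structure is unchanged near $K$, and $K$ is holomorphically convex in $\inte N$;
\item $\dist(g_t,g)<\ep$ on $K$, and $\vp\circ g_t>c-1$ on $\Sigma\setminus K$, for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
If there is no critical point, apply Proposition~\ref{prop-lift} with $\psi_s=\vp$. Otherwise let $x_0$ be the critical point. We may assume that $\vp(x_0)=0$. By the Morse lemma there is a smooth chart $U_0$ about $x_0$, containing no other critical point, with real coordinates $(x',x'')\in\R^{2n-\mu}\times\R^\mu$ in which
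\[
\vp=-|x'|^2+|x''|^2.
\]
By Lemma~\ref{lem-index}, $\mu\geq k+1$. Fix a smooth function $0\leq\theta\leq1$ with compact support in $U_0$ that equals $1$ near $x_0$. Fix also $c''>c'$ such that $[c',c'']$ contains no critical value. For small $r>0$, and for $v\in\R^\mu$ with $|v|\leq4r$, define
\[
\vp^*=\vp+2r^2\theta,\qquad\vp_v=\vp+2\theta\ipr{v,x''}+|v|^2 .
\]
These functions differ from $\vp$ by $O(r)$ in the $C^2$ norm, so they are $q$-convex. Let
\[
U=\{|x'|<2r,\ |x''|<r\}.
\]
For small $r$ we have $\theta=1$ on $U$. Where $\theta=1$,
\begin{equation}\label{eq-tilt}
\vp_v=-|x'|^2+|x''+v|^2 .
\end{equation}
Hence, for small $r$, the only critical value of $\vp^*$ in $[c,c'']$ is $2r^2$, and the only critical value of $\vp_v$ in $[c,c'']$ is $0$. We proceed in four steps. After each deformation we again denote the map by $g$.

\smallskip
\emph{Step 1: approaching the critical point.}
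Apply Proposition~\ref{prop-lift} with $\psi_s=\vp^*$ and $[a,b]=[c,r^2]$. We obtain
\begin{equation}\label{eq-step1}
\vp\circ g>r^2-2r^2\,\theta\circ g\geq-r^2\quad\text{on }\Sigma\setminus\inte S.
\end{equation}
In particular, the compact set
\[
Z=\{s\in\Sigma\setminus\inte S:\ \vp(g(s))\leq r^2/2\}
\]
is contained in $\Sigma_0=g^{-1}(U_0)$.

\smallskip
\emph{Step 2: absorbing the preimage of the stable disc.}
Choose a smooth map $\beta:\Sigma_0\to\R^\mu$ with
\begin{equation}\label{eq-beta}
|\beta-x''\circ g|<r/32,
\end{equation}
such that $0$ is a regular value both of $\beta$ and of its restriction to $bS\cap\Sigma_0$. Put $W=\beta^{-1}(0)\setminus\inte S$. On $W$ we have $|x''\circ g|<r/32$, and hence $|x'\circ g|<3r/2$ by \eqref{eq-step1}. So $g(W)$ lies in a compact subset of $U$. Since $g$ is proper, $W$ is a compact submanifold. It meets $bS$ transversally along its boundary, and it is either empty or of dimension
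\[
2k-\mu\leq k-1.
\]

Choose an open set $O$ with $W\subset O\Subset g^{-1}(U)\setminus K$. Let $N$ be the union of $S$ and a thin closed tubular neighborhood of $W$ in $O$, with corners smoothed. Then $W\subset\inte N$. A handle decomposition of $W$ relative to its boundary shows that $N$ is obtained from $S$ by attaching handles of index at most $k-1$ inside $O$. Lemma~\ref{lem-handle} deforms $g$ to a map $\hat g$ such that $(N,\hat g)$ is a pair, $\hat g(O)\subset U$, and $\hat g$ is as close to $g$ outside $O$ as we wish.

\smallskip
\emph{Step 3: choosing the weights.}
The set $Z'=(Z\cup\overline O)\setminus\inte N$ is a compact subset of $\{s\in\Sigma_0:\beta(s)\neq0\}$. Choose a continuous function $0\leq\omega\leq1$, equal to $1$ on $Z'$, with compact support in that open set. Define
\[
v(s)=4r\,\omega(s)\frac{\beta(s)}{|\beta(s)|},\qquad\psi_s=\vp_{v(s)},
\]
with $v=0$ outside $\supp\omega$. Then $\psi$ is a family of weights. We claim that
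\begin{equation}\label{eq-above}
\psi_s(\hat g(s))>r^2/8\quad\text{for }s\in\Sigma\setminus\inte N.
\end{equation}

If $s\in O\setminus\inte N$, then $|v(s)|=4r$ and $\hat g(s)\in U$. So \eqref{eq-tilt} gives
\[
\psi_s(\hat g(s))\geq-4r^2+9r^2.
\]
Now let $s\notin O\cup\inte N$. Where $v(s)\neq0$, we have $\ipr{v(s),\beta(s)}\geq0$, and therefore $2\ipr{v(s),x''(g(s))}\geq-r^2/4$ by \eqref{eq-beta}. Thus
\[
\psi_s(g(s))\geq\vp(g(s))+|v(s)|^2-r^2/4 .
\]
If $s\in Z$, then $|v(s)|=4r$, and the right side exceeds $14r^2$ by \eqref{eq-step1}. If $s\notin Z$, then it exceeds $r^2/4$ by the definition of $Z$. The functions $\vp_v$ are Lipschitz on compact sets, uniformly in $v$. So \eqref{eq-above} holds if $\hat g$ is close enough to $g$ outside $O$.

\smallskip
\emph{Step 4: leaving the critical point.}
No $\psi_s$ has a critical value in $[r^2/8,c'']$. By \eqref{eq-above}, Proposition~\ref{prop-lift} applies to $(N,\hat g)$ on this interval. It gives a pair $(N,g_1)$ with $\psi_s(g_1(s))>c''$ on $\Sigma\setminus\inte N$. Since $\psi_s-\vp=O(r)$, this pair is above level $c'$ when $r$ is small.

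Property (1) comes from Lemma~\ref{lem-handle}. The three deformations, in Steps 1, 2 and 4, are as small as we wish on $K$. Each of them lowers $\vp\circ g$ by at most $O(r)$. For Steps 1 and 4 this follows from part (2) of Proposition~\ref{prop-lift}, and for Step 2 it holds because $|\vp|<4r^2$ on $U$. This proves (2).
\end{proof}

\section{Proof of Theorem~\ref{thm-oka}}

Choose regular values $c_1<c_2<\cdots$ tending to infinity, with $c_1<\min\vp$, such that each set $\{c_j\leq\vp\leq c_{j+1}\}$ contains at most one critical point. The pair $(S_1,g_1)=(\emptyset,g)$ is above level $c_1$. Put $K_0=\emptyset$.

Suppose that $(S_j,g_j)$ is above level $c_j$ and that $K_{j-1}\subset\inte S_j$. The set $\{\vp\circ g_j\leq c_j\}$ is a compact subset of $\inte S_j$. Choose a sublevel set $K_j\subset\inte S_j$ of a strictly plurisubharmonic defining function of $S_j$, whose interior contains both this set and $K_{j-1}$. Proposition~\ref{prop-cross} gives a pair $(S_{j+1},g_{j+1})$ above level $c_{j+1}$. It also gives a deformation $g_t$, $j\leq t\leq j+1$, for which we may require that
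\begin{gather}
\dist(g_t,g_j)+|\vp\circ g_t-\vp\circ g_j|<2^{-j}\quad\text{on }K_j,\label{eq-conv}\\
\vp\circ g_t>c_j-1\quad\text{on }\Sigma\setminus K_j.\label{eq-high}
\end{gather}

Let $Y=\bigcup_j\inte K_j$. From stage $j$ on, the complex structure near $K_j$ does not change, so $Y$ is a complex manifold. The homotopies of the stable structure are also eventually stationary near each $K_j$. Hence the complex structure of $Y$ induces the original stable structure up to homotopy. Each $K_j$ is holomorphically convex in the Stein manifold $\inte S_{j+1}$, which contains $K_{j+1}$. By the Oka--Weil theorem and successive approximation, $Y$ is Stein.

By \eqref{eq-conv}, as $t\to\infty$ the maps $g_t$ converge locally uniformly on $Y$ to a holomorphic map $f$. Thus $H(s,t)=g_t(s)$ and $H(s,\infty)=f(s)$ define a continuous map on
\[
\mathcal W=\bigl(\Sigma\times[1,\infty)\bigr)\cup\bigl(Y\times\{\infty\}\bigr).
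\]

To see that $H$ is proper, let $s\notin K_j$. As long as $s\notin K_l$, where $l\geq j$, \eqref{eq-high} gives $\vp(g_t(s))>c_j-1$ for $l\leq t\leq l+1$. If $s$ lies in some later $K_l$, then from the first such stage on, $\vp(g_t(s))$ changes by less than $1$ in total, by \eqref{eq-conv}. So $\vp(H(s,t))>c_j-2$ whenever $s\notin K_j$ and $t\geq j$. The part of $\{\vp\circ H\leq c_j-2\}$ with $t\geq j$ is therefore contained in the compact set $K_j\times[j,\infty]$. The part with $t\leq j$ is compact, because $g$ is proper and only finitely many deformations are involved. Hence $H$ is proper. Reparametrizing $[1,\infty]$ as $[0,1]$ proves the first assertion.

By Quillen's description \cite{Qu}, $MU^{2p}(X)$ is the group of cobordism classes of proper complex-oriented maps $\Sigma\to X$ of real codimension $2p$. Since $X$ is complex, a complex orientation of such a map amounts to a stable complex structure on $\Sigma$. The set $\mathcal W$ is open in $\Sigma\times[1,\infty]$, so it is a stably complex manifold with boundary $\Sigma\sqcup Y$. After smoothing, $H$ is a cobordism from $g$ to $f$. Finally, the fibers of $f$ are compact analytic subsets of a Stein manifold, so $f$ is finite. \qed

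\section{Proof of Theorem~\ref{thm-hodge} and its corollaries}

\subsection{Proof of Theorem~\ref{thm-hodge}}
Put $k=n-p$. The map $MU^{2p}(X)\to H^{2p}(X,\Z)$ sends the class of $g:\Sigma\to X$ to the Poincar\'e dual of the Borel--Moore class $g_*[\Sigma]$.

If (3) holds, Theorem~\ref{thm-oka} shows that $\alpha$ is dual to $f_*[Y]$, where $f$ is a finite holomorphic map from a $k$-dimensional Stein manifold $Y$. If $Y_i$ are the components of $Y$, then by Remmert's proper mapping theorem
\[
f_*[Y]=\sum_i\deg(f|_{Y_i})\,[f(Y_i)]
\]
is an effective analytic cycle of dimension $k$. Its support is a finite image of a Stein manifold, and so is Stein. Thus (3) implies (2), and clearly (2) implies (1).

If $\alpha$ is the class of $\sum n_iZ_i$, resolve the singularities of each $Z_i$ \cite{BM}. Take $|n_i|$ copies of each resolution, with the opposite stable complex structure when $n_i<0$. Their disjoint union maps properly to $X$ and defines a class in $MU^{2p}(X)$ lying over $\alpha$. Thus (1) implies (3).

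For the statement about multiples, it suffices to lift $m\alpha$ to stable cohomotopy, since the sphere spectrum maps to $MU$. The successive obstructions to lifting through the Postnikov tower of the sphere spectrum are additive. They lie in the groups $H^{2p+j+1}(X,\pi_j^s)$ for $j\geq1$, which vanish for $j>2n$. The stable homotopy groups $\pi_j^s$ are finite for $j\geq1$, so we may take $m=\prod_{j=1}^{2n}|\pi_j^s|$.

The obstructions to lifting $\alpha$ itself to $MU^{2p}(X)$ lie in the groups $H^{2p+2j+1}(X,\pi_{2j}MU)$ for $j\geq1$. By Lemma~\ref{lem-index}, these vanish when $2p+3>n+q-1$. \qed

\subsection{Proof of Corollary~\ref{cor-zq}}
The domain $\Omega$ has finite topology, and $H^{2p}(\Omega,\Q)=0$ for $p\geq n$. So by Theorem~\ref{thm-hodge} it suffices to show that $\Omega$ is $q$-complete. Let $\rho$ be a smooth defining function on $\overline\Omega$ and put $t=-\rho>0$. For $\ep>0$, the exhaustion $\vp-\ep\log t$ has complex Hessian
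\[
\mathcal H_\vp+\frac\ep t\mathcal H_\rho+\frac\ep{t^2}|\partial\rho|^2 ,
\]
where $\mathcal H$ denotes the complex Hessian. If $C_1$ is large, this form has $n-q+1$ positive eigenvalues wherever $t\geq C_1\ep$, because $\mathcal H_\vp$ does.

Cover $\partial\Omega$ by finitely many open sets, on each of which there is a subbundle $V\subset\ker\partial\rho$ of rank $n-q$ where $\mathcal H_\vp$ and $\mathcal H_\rho$ are both uniformly positive. On each of these sets choose a bounded $(1,0)$-field $L$ with $\partial\rho(L)=1$. On a vector $v+\lambda L$ with $v\in V$, the Hessian is at least
\[
\Bigl(1+\frac\ep t\Bigr)\bigl(c|v|^2-C|\lambda|^2\bigr)+\frac\ep{t^2}|\lambda|^2 ,
\]
with $c,C>0$ independent of $\ep$. Where $t<C_1\ep$ we have $1+\ep/t\leq(C_1+1)\ep/t$. So if $\ep$ is small, this form is positive definite there. \qed

\subsection{Proof of Corollary~\ref{cor-proj}}
Let $\sigma_1,\dots,\sigma_p$ be the sections, and give the line bundle a metric of positive curvature. The function $-\log\sum|\sigma_j|^2$ exhausts $Z\setminus T$. Its complex Hessian equals the curvature form on the kernel of the differential of
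\[
[\sigma_1:\dots:\sigma_p]:Z\setminus T\to\C\mathbb P^{p-1},
\]
and this kernel has dimension at least $n-p+1$. So $Z\setminus T$ is $p$-complete, and Theorem~\ref{thm-hodge} applies with $q=p$. \qed

\section{Examples}\label{sec-examples}

We show that the range $p\geq q$ in Theorem~\ref{thm-hodge} is optimal. Let $2\leq q\leq n-1$, let $Z$ be a projective manifold of dimension $n$, and let $T$ be a smooth complete intersection of $q$ very ample divisors from one linear system. As in the preceding proof, $X=Z\setminus T$ is $q$-complete.

Suppose that $1\leq p<q$. The restriction map $H^{2p}(Z,\Q)\to H^{2p}(X,\Q)$ is injective, since $T$ has real codimension $2q$. An analytic cycle of codimension $p$ in $X$ has dimension greater than $\dim T$. By the theorems of Remmert--Stein and Chow, it extends to an algebraic cycle in $Z$. Therefore a class in $H^{2p}(Z,\Q)$ restricts to a rational multiple of an analytic class on $X$ if and only if it is algebraic on $Z$.

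If $Z$ is an abelian variety, then $H^{2p}(Z,\Q)$ contains classes that are not of type $(p,p)$. No nonzero multiple of the restriction of such a class is analytic. So the conclusion of Theorem~\ref{thm-hodge} fails on $X$ in every codimension $1\leq p<q$, although it holds in every codimension $p\geq q$. For general $Z$, the assertion that the classes of type $(p,p)$ become analytic on $X$ when $p<q$ is precisely the classical Hodge conjecture for $Z$ in that codimension.

\end{document}
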